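\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Finite time blow up for the defocusing energy-supercritical nonlinear Schr\"odinger equations of fourth order\\ in every dimension $d\geq5$}
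\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing equation $iu_t+\Delta^2u+|u|^{p-1}u=0$ on $\R^d$. We prove that there is an absolute constant $p_0$ such that, for every $d\geq5$ and every odd $p\geq p_0$, some radial Schwartz solution blows up in finite time. The range of dimensions is sharp, since for $d\leq4$ all powers are energy-subcritical. The singularity is formed by the collapse of a spherical cavity, and it is faster than the self-similar rate. The proof is not computer-assisted.
\end{abstract}

\begin{center}
\begin{minipage}{125mm}
{\small {\bf Key Words:} Defocusing, Energy-supercritical, Fourth order Schr\"odinger equations, Finite time blow up, Collapsing cavity.}\\
{\small {\bf AMS Classification:} 35Q55, 35B44, 35C20.}
\end{minipage}
\end{center}

\section{Introduction}

Schr\"odinger equations with a bi-Laplacian go back to the work of Karpman \cite{Ka} and Karpman and Shagalov \cite{KS} on higher order dispersion in nonlinear optics. This paper concerns the defocusing pure power model
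\begin{equation}\label{eq}
\left\{\begin{aligned}
&iu_t+\Delta^2u+|u|^{p-1}u=0,\quad (t,x)\in\R\times\R^d,\\
&u(0)=u_0,
\end{aligned}\right.
\end{equation}
where $p\geq3$ is an odd integer. Its flow conserves the mass $\|u\|_2^2$ and the positive energy
\[
E(u)=\frac12\int_{\R^d}|\Delta u|^2dx+\frac1{p+1}\int_{\R^d}|u|^{p+1}dx .
\]
The scaling $u\mapsto\lambda^{\frac4{p-1}}u(\lambda^4t,\lambda x)$ preserves the equation and the norms of $L^{d(p-1)/4}$ and $\dot H^{s_c}$, where $s_c=\frac d2-\frac4{p-1}$. The equation is energy-supercritical when $s_c>2$, that is, when $d\geq5$ and $p>1+\frac8{d-4}$.

Since $H^k$ is an algebra for $k>d/2$, each $u_0$ in the Schwartz class generates a unique maximal solution. This solution is smooth, and it can be continued as long as it stays bounded.

\begin{definition}[Blow up]
The solution \emph{blows up at time} $T<\infty$ if it exists on $[0,T)$ and $\limsup_{t\nearrow T}\|u(t)\|_\infty=\infty$.
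\end{definition}

The global theory of \eqref{eq} has been developed up to the energy-critical exponent. Pausader \cite{Pa1} proved global well-posedness in $H^2$ for all subcritical powers, and for the critical power with radial data. The radial assumption was removed by Pausader \cite{Pa2} for $d=8$ and by Miao, Xu and Zhao \cite{MXZ2} for $d\geq9$. For the focusing critical equation, Miao, Xu and Zhao \cite{MXZ1} and Pausader \cite{Pa3} proved that radial solutions below the ground state scatter. The blow up results of Boulenger and Lenzmann \cite{BL} use the focusing sign in an essential way.

Much less is known beyond the critical exponent. Pausader \cite{Pa2} showed that the cubic equation is ill-posed in $H^2$ for $d\geq9$. Miao and Zheng \cite{MZ} proved, for $d\geq9$ and a range of powers, that a solution which stays bounded in $\dot H^{s_c}$ is global and scatters. Neither result decides the basic problem.

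\begin{question}\label{qu}
In which dimensions are the Schwartz solutions of \eqref{eq} global for every odd $p$?
\end{question}

For second order equations the corresponding problem was solved recently. After the example of Tao \cite{Tao} for systems, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained blow up for the defocusing Schr\"odinger equation, for some powers in dimensions $d\geq5$, from smooth implosions of a compressible gas; see also \cite{CGSS}. Self-similar profiles were then found with computer assistance by Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} for $(d,p)=(3,27),(4,9),(5,7)$, and in \cite{OA} for $d=12$ and large $p$. For defocusing wave equations we refer to \cite{SWZ,SWZ2,CIP}. We know of no published blow up result for \eqref{eq}. Our main result is the following.

\begin{theorem}[Finite time blow up]\label{main}
There is an absolute constant $p_0$ with the following property. Let $d\geq5$ and let $p\geq p_0$ be odd. Then there are $\beta\in(0,\frac14)$, $T>0$ and a radial Schwartz function $u_0$ such that the solution of \eqref{eq} blows up at time $T$. More precisely,
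\[
\|u(t)\|_\infty\simeq(T-t)^{-\frac{4(1-\beta)}{3(p-1)}},\qquad
\|u(t)\|_{L^{d(p-1)/4}}\gtrsim(T-t)^{-\frac{4(1-4\beta)}{3(p-1)}} .
\]
The solution extends smoothly to $([0,T]\times\R^d)\setminus\{(T,0)\}$, and $|u(t,x)|\leq C_N(T-t)^N$ for $|x|\leq\frac12(T-t)^\beta$ and every $N$.
\end{theorem}

As $\frac43(1-\beta)>1$, the amplitude grows faster than the self-similar rate $(T-t)^{-1/(p-1)}$. By Sobolev embedding the $\dot H^{s_c}$ norm diverges like a power, so an a priori bound on this norm, as assumed in \cite{MZ}, can fail. Combining the theorem with the subcritical theory \cite{Pa1} and with scaling, we answer Question \ref{qu}.

\begin{corollary}
The Schwartz solutions of \eqref{eq} are global for every odd $p$ if and only if $d\leq4$. For $d\geq5$, odd $p\geq p_0$ and $0\leq s<s_c$, there are blow up solutions whose energy and initial $H^s$ norm are arbitrarily small.
\end{corollary}

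The constant $p_0$ given by the proof is very large. We do not treat powers close to $1+\frac8{d-4}$, and we make no claim about stability.

Let us describe the mechanism. When the phase $\Phi$ of $u$ is large, \eqref{eq} is approximated by a fluid with velocity $-4|\nabla\Phi|^2\nabla\Phi$. Its sound speed vanishes where $\nabla\Phi=0$, in particular at the center of any smooth radial flow. We therefore leave the center empty and let a cavity of radius $(T-t)^\beta$ collapse, as Rayleigh \cite{Ra} and Hunter \cite{Hu} did for water. For $p=\infty$ the fluid is incompressible, and conservation of energy gives $\beta=\frac4{3d+4}$. The fluid approximation improves as $t\nearrow T$ exactly when $\beta<\frac14$. This is the condition $d>4$.

The link between defocusing blow up and fluid singularities is due to \cite{MRRS}. The plan of correcting a fluid solution to all orders and then solving backward in time is that of Shao, Wei and Zhang \cite{SWZ}, and the backward compactness argument goes back to Merle \cite{Me}. Three things have to be added here.
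\begin{itemize}
\item We construct the cavity by shooting, with bounds uniform in $d\geq5$.
\item The fluid approximation fails at the edge of the cavity. There we insert a boundary layer of the kind studied in \cite{HM,GP}, and match it with the fluid to all orders.
\item The linearized flow has a potential much larger than $(T-t)^{-1}$, and no Galilean transformation is available to move with the fluid. We divide the perturbation by the background, as in \cite{LM}, and find an exact identity for $\Delta^2$ (Lemma \ref{identity}) which yields a positive energy with polynomial growth.
\end{itemize}

Section 2 fixes the notation, and Section 3 constructs the cavity. Section 4 solves the model problems in the layer and in the fluid. They are combined in Section 5 into a formal solution. The energy estimate is proved in Section 6, and Theorem \ref{main} in Section 7.

\section{Notations}

We write $X\lesssim Y$ for $X\leq CY$, and $X\simeq Y$ for $X\lesssim Y\lesssim X$. Constants may depend on $d$ and $p$. From now on the blow up time is $t=0$, and
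\[
\tau=-t,\qquad r=|x|,\qquad \ell=\frac2{p-1},\qquad F(u)=|u|^{p-1}u .
\]
Note that $\mathbb Z\subset\ell\mathbb Z$. All functions of $x$ are radial. For a radial velocity $V$ we put $\dv V=V_r+\frac{d-1}rV$ and $D_t=\partial_t+V\partial_r$. The notation $O(\tau^\infty)$ means $O(\tau^N)$ for every $N$. We fix a smooth function $0\leq\chi\leq1$ with $\chi=1$ on $[-1,\infty)$ and $\chi=0$ on $(-\infty,-2]$.

A function $f(Z)$ is a \emph{symbol of order $m$ at $-\infty$} if $f^{(j)}=O(|Z|^{m-j})$ there for all $j$. Every asymptotic expansion below may be differentiated term by term. For $m\in\ell\mathbb Z$ we use two classes, in which the $P_j$ denote polynomials.
\begin{itemize}
\item $\cF^m$ consists of the smooth functions on $(0,1]$ with an expansion $\sum_{j\geq0}z^{m+j\ell}P_j(\log z)$ as $z\to0$.
\item $\cG^m$ consists of the smooth functions on $\R$ with an expansion $\sum_{j\geq0}Z^{m-j\ell}P_j(\log Z)$ as $Z\to+\infty$, and with each derivative of at most polynomial growth as $Z\to-\infty$.
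\end{itemize}

\section{The collapsing cavity}

Put $u=\rho^{1/2}e^{i\Phi}$ and $h=|u|^{p-1}$, so that $\rho=h^\ell$. Keeping the terms of highest order in $\Phi$ in \eqref{eq} gives
\begin{equation}\label{euler}
\Phi_t=\Phi_r^4+h,\qquad \ell D_th+h\dv V=0,\qquad V=-4\Phi_r^3 .
\end{equation}
We look for solutions of the form
\begin{equation}\label{ansatz}
V=-\frac r\tau U(y),\quad h=\Big(\frac r\tau\Big)^{4/3}H(y),\quad \frac{12}\ell\Phi_r^2h=\Big(\frac r\tau\Big)^2C(y),\quad y=\log\frac r{\tau^\beta}.
\end{equation}
Thus $C$ is a constant multiple of $U^{2/3}H$. We set
\[
w=\beta-U,\qquad \Gamma=w^2-C,\qquad \delta=\frac{1-4\beta}{3\beta},\qquad z=1-\tau r^{-1/\beta}=1-e^{-y/\beta}.
\]
The edge of the cavity will be $z=0$, and $z=1$ is the blow up time.

\begin{proposition}[Cavity profile]\label{cavity}
There is an absolute $\ell_0>0$ such that for $d\geq5$ and $0<\ell\leq\ell_0$ the following holds. There are $\beta\in(0,\frac14)$, $z_0>0$ and smooth functions $\varphi_0,\xi_0,H_0$ on $[-2z_0,1]$ such that
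\[
\Phi^E=r^{-\delta}\varphi_0(z),\qquad \Phi^E_r=r^{-1-\delta}\xi_0(z),\qquad h^E=r^{-4-4\delta}H_0(z)
\]
solve \eqref{euler}. Moreover:
\begin{enumerate}
\item[\rm(i)] $\xi_0>0$, $4\xi_0(0)^3=\beta$, and $H_0(z)/z$ is smooth and positive;
\item[\rm(ii)] $w>0$ for $y>0$. In $[0,\infty)$ the function $\Gamma$ vanishes only at $0$ and at one point $y_s>0$. Both zeros are simple, and $\Gamma<0$ between them.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $\ell$ is smaller than an absolute constant, and $dU$ is the product of $d$ and $U$.

{\bf Step 1: the phase plane.} Differentiating the first equation of \eqref{euler} gives $D_tV+12\Phi_r^2h_r=0$. With $m=dU-\frac43\ell(1-U)$, the system becomes
\[
wU'+U(1-U)=\ell C\Big(\frac{H'}H+\frac43\Big),\qquad \ell w\frac{H'}H=U'+m .
\]
Let $\kappa=\frac43\ell(1-\beta)$ and $q(U)=w(dU-\kappa)-U(1-U)$. Then $\Gamma U'=J_1$ and $\ell\Gamma H'/H=J_2$, where
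\begin{align*}
J_1&=C(dU-\kappa)-wU(1-U)=wq-(dU-\kappa)\Gamma,\\
J_2&=wm-U(1-U)+\tfrac43\ell C=q-\tfrac43\ell\Gamma .
\end{align*}
Note that $wJ_2-J_1=m\Gamma$. We change the independent variable so that $\dot y=-\Gamma$, and obtain
\begin{equation}\label{ode}
\dot U=-J_1,\qquad \dot C=-C\Big(\frac{2J_1}{3U}+\frac{J_2}\ell\Big),\qquad
\dot\Gamma=\gamma J_1+\frac{CJ_2}\ell,\qquad \gamma=2w+\frac{2C}{3U}.
\end{equation}
We let $\beta$ vary in $[\beta_0,\beta_1]$, where
\[
\beta_0=\frac{4(1+\ell)}{3d+4(1+\ell)},\qquad \beta_1=\frac9{2(3d+4)} .
\]
Since $d\geq5$, we have $\frac{20}{19}\leq d\beta\leq\frac32$ and $\beta<\frac14$ on this interval. The quadratic polynomial
\[
q(\beta s)/\beta=-(d-1)\beta s^2+(d\beta+\kappa-1)s-\kappa
\]
is negative at $s=\frac43\ell$ and at $s=1$, and positive for $40\ell\leq s\leq\frac1{100}$. Hence $q$ has two roots with
\begin{equation}\label{roots}
\tfrac43\ell\beta<U_-<40\ell\beta,\qquad \tfrac1{100}\beta<U_+<\beta .
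\end{equation}
For $U_-\leq U\leq\beta$ we have $dU-\kappa\geq m>0$.

The points $P_\pm=\{U=U_\pm,\ \Gamma=0\}$ are equilibria of \eqref{ode}. In the coordinates $(U,\Gamma)$ the Jacobian there is
\[
\begin{pmatrix}-wq'& dU-\kappa\\ (\gamma w+w^2/\ell)q'&-\gamma(dU-\kappa)-\frac43w^2\end{pmatrix},
\]
with determinant $-w^2q'm/\ell$. At $P_+$ the determinant is positive. The trace is negative, since $-q'<dU<2(dU-\kappa)$. So $P_+$ is a sink. The point $P_-$ is a saddle. Its off-diagonal entries are positive, so the components of its stable eigenvector are nonzero and have opposite signs.

{\bf Step 2: the edge of the cavity.} The point $U=\beta$, $C=0$ is also a saddle. Its linearization is
\[
\dot w=-\beta(1-\beta)w+(d\beta-\kappa)C,\qquad \dot C=\ell^{-1}\beta(1-\beta)C .
\]
The unstable manifold is an analytic curve $w=cC+O(C^2)$ with $c>0$. It depends continuously on $\beta$. Along it $C'=\ell^{-1}\beta(1-\beta)+O(C)$. Thus $U$ and $C$ are analytic functions of $y$ across the point where $C=0$, which we place at $y=0$. Let $\mathcal O_\beta$ be the branch $C>0$. It starts in
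\[
\Omega=\{0<U<\beta,\ \Gamma<0,\ J_1>0\},
\]
where $U$ decreases.

Solutions of \eqref{euler} satisfy $\partial_t(\rho\Phi_r^4+\frac\ell{1+\ell}\rho h)+\dv(\rho V(\Phi_r^4+h))=0$. Put
\[
\omega=\frac h{\Phi_r^4}=\frac{4\ell C}{3U^2},\qquad K=e^{(d+\frac43(1+\ell))y}H^\ell U^{4/3},\qquad \alpha=d\beta-\tfrac43(1-\beta)(1+\ell).
\]
Then the conservation law reads
\[
\Big(K\Big[w-\omega\Big(U-\frac{\ell\beta}{1+\ell}\Big)\Big]\Big)'=\alpha K\Big(1+\frac{\ell\omega}{1+\ell}\Big).
\]
Here $K(0)=0$, and $\alpha\geq0$ with equality only at $\beta_0$. So as long as $\mathcal O_\beta$ stays in $\Omega$,
\begin{equation}\label{flux}
w\geq\omega\Big(U-\frac{\ell\beta}{1+\ell}\Big),\quad\text{with equality if }\beta=\beta_0 .
\end{equation}

{\bf Step 3: the alternatives.} We claim that one of the following occurs.
\begin{enumerate}
\item[(I)] $\mathcal O_\beta$ reaches $U<U_-$ without leaving $\Omega$.
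\item[(II)] It leaves $\Omega$ by crossing $\Gamma=0$ transversally at a point with $U>U_-$.
\item[(III)] It stays in $\Omega$ and converges to $P_+$.
\item[(IV)] It stays in $\Omega$ and converges to $P_-$.
\end{enumerate}
Suppose (I) fails. At a point with $J_1=0$, $\Gamma<0$ and $U\geq U_-$ we have $J_2<0$, hence $\dot J_1=(dU-\kappa)\dot C>0$. The orbit cannot leave $\Omega$ there. If it reaches $\Gamma=0$ in finite time, it does so at a point which is not an equilibrium. Then $q>0$ and $\dot\Gamma>0$, which is (II). Otherwise it stays in $\Omega$. It is bounded, since $\dot C<0$ for large $C$. As $U$ is monotone, the orbit converges to a point with $J_1=0$, and this point is an equilibrium. There $m\Gamma=0$, so it is $P_+$ or $P_-$. This proves the claim.

{\bf Step 4: the choice of $\beta$.} For $\beta=\beta_0$ and $U\geq U_-$, \eqref{flux} gives $\omega\geq w/U$. Hence $C/w^2\geq3U_-/(4\ell\beta)>1$ by \eqref{roots}. This excludes (II)--(IV), so (I) holds.

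Now let $\beta=\beta_1$ and suppose that (I) holds. Put $s=U/\beta$ and $j=1-s-s\omega<1$, and consider $s_0\leq s\leq\frac1{100}$, where $s_0=e^{-20}/100$. In this range $q>0$, so $J_2>0$. Also $0<J_1\leq dUC$. Therefore
\[
\partial_U\omega=\omega\Big(\frac{J_2}{\ell J_1}-\frac4{3U}\Big)\geq\frac{4J_2}{3dU^3}-\frac{4\omega}{3U},\qquad
J_2\geq U(dw-1+U+U\omega)-\tfrac43\ell\beta .
\]
In terms of $j$ this says
\[
-s\,\partial_sj\geq\frac{d-4}{3d}\,j+1+\frac4{3d}-\frac4{3d\beta_1}-\frac{2\ell}s\geq\frac{d-4}{3d}\,j+\frac19-\frac{2\ell}s .
\]
By \eqref{flux}, $j\geq-2\ell/s_0$. So $-s\partial_sj\geq\frac1{10}$ for small $\ell$, and $j(s_0)\geq j(\frac1{100})+2>1$. This is a contradiction.

The set of $\beta$ for which (I) holds is relatively open in $[\beta_0,\beta_1]$. It contains $\beta_0$ and not $\beta_1$, so it has a boundary point $\beta$, at which (I) fails. If (II) held at $\beta$, nearby orbits would also cross $\Gamma=0$ before reaching $U_-$. If (III) held, they would be trapped near the sink. Hence (IV) holds, and we fix this $\beta$.

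{\bf Step 5: beyond the sonic point.} The stable manifold of $P_-$ is an analytic curve on which $\Gamma$ is a coordinate and $\Gamma'=-\dot\Gamma/\Gamma$ is analytic and positive. So the solution reaches $P_-$ at a finite $y_s$ and continues analytically into $\{0<U<U_-,\ C>0,\ \Gamma>0\}$. In this region $J_1<0$ and $J_2<0$. Thus $U$ and $C$ decrease, and $\Gamma$ increases.

The quantity $N=\ell C/U$ satisfies
\begin{equation}\label{Neq}
\ell\Gamma\frac{N'}N=U\Big(dw-1+U-\frac d3N\Big)+\ell\Big(\frac43C-w(1-U)+\frac49(1-\beta)N\Big).
\end{equation}
When $N=\beta$ both brackets are negative, because $d\beta\leq\frac32$, $C<\beta/4$ and $U<40\ell\beta$. At $P_-$ we have $N<\frac34\beta$. So $N<\beta$ for all $y>y_s$. Consequently $U'/U$ is bounded, the solution is global with $U,C>0$, and $(U,C)\to(0,0)$ as $y\to\infty$.

By \eqref{Neq}, $N'/N\leq-\frac5{9\beta}+O(U)$. So $N\to0$ exponentially. Both $U'/U$ and $N'/N$ are smooth functions of $(U,N)$ near the origin, equal to $-1/\beta$ at the origin. Hence $\tilde U=U/(1-z)$ and $\tilde N=N/(1-z)$ have positive limits as $z\to1$. They solve a regular differential equation in $z$, so they are smooth up to $z=1$.

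Finally put $\xi_0=(\tilde U/4)^{1/3}$ and $H_0=\frac43\xi_0^4\tilde N/\tilde U$. The form $\Phi_r^E\,dr+((\Phi_r^E)^4+h^E)\,dt$ is closed, and it is homogeneous of nonzero degree under $(t,r)\mapsto(\lambda t,\lambda^\beta r)$. Its homogeneous primitive is $r^{-\delta}\varphi_0$, with $\delta\varphi_0=\beta^{-1}(1-z)(\xi_0^4+H_0)-\xi_0$.
\end{proof}

From now on $d$, $p$ and the profile are fixed. We use the variables
\[
\eps=r^\delta,\qquad \eta=\eps^{2/3},\qquad Z=z/\eta .
\]
Here $\eps$ is the local semiclassical parameter, and $\eta$ is the width of the boundary layer. We have $r^{1/\beta}=r^4\eps^3$. In the coordinates $(\eta,z)$,
\begin{equation}\label{fields}
\partial_t=r^{-1/\beta}\partial_z,\qquad \Lambda:=r\partial_r=\tfrac23\delta\,\eta\partial_\eta+\beta^{-1}(1-z)\partial_z .
\end{equation}

\section{The model problems}

Let $\mu=H_0'(0)>0$ and $c_0=6\xi_0(0)^2/\beta^2$.

\begin{lemma}[Layer profile]\label{layer}
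The equation
\begin{equation}\label{Aeq}
c_0A''=A^p-\mu ZA
\end{equation}
has a positive solution on $\R$ with an expansion $(\mu Z)^{\ell/2}(1+\sum_{j\geq1}a_jZ^{-3j})$ at $+\infty$. At $-\infty$, $A'/A$ is a symbol of order $\frac12$, and $c_0(A'/A)^2/(\mu|Z|)\to1$.
\end{lemma}

\begin{proof}
By scaling we may assume $c_0=\mu=1$. Take a smooth positive function equal to ${\rm Ai}(-Z)$ for $Z\leq-1$ and to $Z^{\ell/2}$ for $Z\geq1$. A large multiple $\overline A$ of it is a supersolution. For $Z_1>4$, the function $(Z_1-4)^{\ell/2}\cos\frac\pi2(Z-Z_1)$ on $|Z-Z_1|\leq1$, extended by zero, is a subsolution below $\overline A$. Monotone iteration from $\overline A$ on an exhausting family of intervals gives a solution with $0<A\leq\overline A$ and $A^{p-1}\geq Z-4$.

Let $A_N$ be a truncation of the formal series which solves \eqref{Aeq} up to $O(Z^{-N})$. For large $Z$ the difference $g=A-A_N$ satisfies $g''=Wg+O(Z^{-N})$, with $W\geq p\min(A,A_N)^{p-1}-Z\geq Z$. It grows at most polynomially. Comparison with $C_NZ^{-N}+\varepsilon e^Z$, $\varepsilon\to0$, gives $g=O(Z^{-N})$. Since $N$ is arbitrary, the equation and interpolation give the expansions of the derivatives.

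At $-\infty$ the term $A^{p-1}$ is exponentially small. By variation of constants, $A/{\rm Ai}(-Z)$ is a positive constant plus a function that decreases rapidly with all its derivatives. The last assertion follows.
\end{proof}

\begin{lemma}[Inner problem]\label{inner}
\
\begin{enumerate}
\item[\rm(i)] For $f\in\cG^m$ there is $g\in\cG^{m-1}$ with $A^{p-1}g-\frac\ell2c_0A^{-2}(A^2g')'=f$.
\item[\rm(ii)] For $f\in\cG^{-1-\ell}$ the function $k=A^{-2}\int_{-\infty}^ZA^2f$ belongs to $\cG^{-\ell}$. If $f$ is a symbol of order $\frac32$ at $-\infty$, then $k$ is a symbol of order $1$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), integrate the expansion of $A^2f\in\cG^{-1}$ at $+\infty$. At $-\infty$, integrate by parts repeatedly, using $A^2=(A^2)'/(2A'/A)$.

For (i), the equation can be solved formally at $+\infty$ by iteration, each step gaining a factor $Z^{-3}$. After summing this series asymptotically, we may assume that $f$ decreases rapidly at $+\infty$. Then $Af$ is a Schwartz function, and $\tilde g=Ag$ has to solve
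\[
-c_0\tilde g''+(pA^{p-1}-\mu Z)\tilde g=(p-1)Af .
\]
The potential grows like $|Z|$ at both ends. The quadratic form of the operator equals $\int(c_0A^2g'^2+(p-1)A^{p+1}g^2)$, which is positive. So there is a Schwartz solution $\tilde g$, and $g$ decreases rapidly at $+\infty$. At $-\infty$ we have $A^2g'=A\tilde g'-A'\tilde g\to0$, and hence
\[
\tfrac\ell2c_0\,g'=A^{-2}\int_{-\infty}^Z(A^p\tilde g-A^2f).
\]
This function and its derivatives have polynomial growth.
\end{proof}

Next we linearize \eqref{euler} at $(\Phi^E,h^E)$. We perturb $\Phi$ by $\dot\Phi=\phi/\eps$ and $\log h$ by $g$, and set
\begin{align*}
\mathcal L_1(\phi,g)&=(r\eps)^4\big(-D_t\dot\Phi+h^Eg\big),\\
\mathcal L_2(\phi,g)&=\tfrac12r^{1/\beta}\big(\ell D_tg-12\rho^{-1}\dv(\rho(\Phi^E_r)^2\dot\Phi_r)\big).
\end{align*}
Here $D_t$ and $\rho$ are those of the profile.

\begin{lemma}[Outer problem]\label{outer}
Let $f_1\in\cF^0$, $f_2\in\cF^{-1}$, $b\in\R$ and $j\geq0$. The system $\mathcal L(\phi,g)=\eta^b(\log\eta)^j(f_1,f_2)$ has on $0<z\leq1$ a solution which is a finite sum $\eta^b\sum_i(\log\eta)^i(\phi_i(z),g_i(z))$, with $\phi_i'\in\cF^0$ and $g_i\in\cF^{-1}$.
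\end{lemma}

\begin{proof}
We find $(\phi_\nu,g_\nu)$ in these classes, meromorphic in $\nu\in\mathbb C$, with $\mathcal L(\eta^\nu\phi_\nu,\eta^\nu g_\nu)=\eta^\nu(f_1,f_2)$. The real part of the residue of $j!\,(\nu-b)^{-j-1}\eta^\nu(\phi_\nu,g_\nu)$ at $\nu=b$ is then the required solution.

The first equation gives $g_\nu\in\cF^{-1}$ in terms of $\phi_\nu$. The second becomes a second order equation for $\phi_\nu$. At $z=1$ its leading coefficient is $\ell/(2H_0)$, so $z=1$ is an ordinary point. For $z<1$ write $\dot\Phi=\tau^{-\lambda}\psi(y)$, with $\lambda=\beta\delta(1-\frac23\nu)$. Then $\tau D_t$ acts on $\psi$ as $\lambda+w\partial_y$. By \eqref{ansatz}, after multiplication by $h^E$ and a nonzero smooth factor, the equation is
\begin{equation}\label{psieq}
\Gamma\psi''+(2\lambda w+b_0)\psi'+(\lambda^2+b_1\lambda)\psi=f .
\end{equation}
Here $b_0$ and $b_1$ are smooth on $[0,\infty)$, $b_0(0)=-\ell C'(0)=\ell\Gamma'(0)<0$, and $f$ is of class $\cF^0$ at $0$ and entire in $\lambda$. The only singular points are $0$ and $y_s$.

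Near $0$, \eqref{psieq} has the form $y\psi''+(\ell+yp_1)\psi'+p_0\psi=\tilde f$ with smooth $p_0,p_1$. We solve the Volterra equation
\[
\psi'(y)=y^{-\ell}\int_0^ys^{\ell-1}(\tilde f-sp_1\psi'-p_0\psi)\,ds
\]
with prescribed $\psi(0)$. Each iteration gains a power of $y$. So $\psi'$ is of class $\cF^0$, and it is entire in $\lambda$. Taking $\tilde f=0$ and $\psi(0)=1$ gives a homogeneous solution $\psi^0$ which is smooth at $0$.

At $y_s$, the Taylor coefficients of a smooth solution are determined by $\psi(y_s)$, through division by the numbers $n\Gamma'(y_s)+2\lambda w(y_s)+b_0(y_s)$, $n\geq0$. After subtracting a Taylor polynomial of high degree, the remainder is again given by a Volterra equation. So for each value of $\psi(y_s)$ there is a unique smooth solution near $y_s$, and it is meromorphic in $\lambda$. Let $\psi^s$ be the homogeneous one with $\psi^s(y_s)=1$.

The two local solutions can be matched meromorphically if the Wronskian of $\psi^0$ and $\psi^s$ does not vanish identically in $\lambda$. Suppose it vanishes at a large real $\lambda$. Then the homogeneous equation has a real solution, smooth on $[0,y_s]$, with a positive maximum. At the maximum point $\Gamma\psi''\geq0$. Also $(2\lambda w+b_0)\psi'\geq0$ there, because the coefficient is negative at $0$ and positive at $y_s$. The last term of \eqref{psieq} is positive. This is a contradiction.
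\end{proof}

\section{Formal solutions}

We look for a solution of \eqref{eq} in the form
\begin{equation}\label{form}
u=\exp\Big(\frac\ell2\big(G-4\log(r\eps)\big)+\frac{i\varphi}\eps\Big)
\end{equation}
with real $G$ and $\varphi$. Then $|u|^{p-1}=(r\eps)^{-4}e^G$ and $\Lambda u=(\theta+i\xi/\eps)u$, where
\[
\xi=(\Lambda-\delta)\varphi,\qquad \theta=\tfrac\ell2(\Lambda G-4-4\delta).
\]
We use $r^4\Delta^2=\Lambda(\Lambda-2)(\Lambda+d-2)(\Lambda+d-4)$ and expand in powers of $i\xi/\eps$. This gives
\[
iu_t+\Delta^2u+F(u)=(r\eps)^{-4}(\cR_1+i\eps\cR_2)\,u,
\]
where, with $\cT=\partial_z-4\xi^3\Lambda$ and a constant $c_1$,
\begin{equation}\label{res}
\begin{aligned}
\cR_1&=-\varphi_z+\xi^4+e^G-\eps^2\cP_2+\eps^4\cP_0,\\
\cR_2&=\tfrac\ell2\cT G-6\xi^2\Lambda\xi+c_1\xi^3+\eps^2\cP_1 .
\end{aligned}
\end{equation}
Each $\cP_j$ is a real polynomial in $\xi$, $\theta$ and their $\Lambda$-derivatives. It has degree $j$ in $\xi$ and \emph{weight} at most $4-j$, where every $\theta$ and every $\Lambda$ has weight one. Moreover, $\cP_2-6\xi^2(\Lambda\theta+\theta^2)$ is a linear combination of
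\begin{equation}\label{P2}
\xi^2,\quad \xi\Lambda\xi,\quad \theta\xi^2,\quad \theta\xi\Lambda\xi,\quad (\Lambda\xi)^2,\quad \xi\Lambda^2\xi .
\end{equation}
Without the $\cP_j$, the equations $\cR_1=\cR_2=0$ are \eqref{euler}, and their linearization at the profile is $\mathcal L$.

We work on $\mathcal M=\{0<\eta<\eta_0,\ -\eta\log^2\eta\leq z\leq1\}$ with $\eta_0$ small.

\begin{definition}
For $a,b\in\ell\mathbb Z$, let $\cC^{a,b}$ be the class of smooth functions on $\mathcal M$ with the following two properties.
\begin{enumerate}
\item[(a)] On $Z\leq2$ there is an expansion $\sum_{j\geq0}\eta^{a+j\ell}P_j(\log\eta;Z)$ as $\eta\to0$. Here $P_j$ is a polynomial in $\log\eta$, and each derivative of its coefficients grows at most polynomially as $Z\to-\infty$.
\item[(b)] On $Z\geq1$ the function is polyhomogeneous conormal in the variables $(z,1/Z)$. The exponents lie in $a+\ell\mathbb N_0$ at $z=0$ and in $b+\ell\mathbb N_0$ at $1/Z=0$, and each power carries finitely many logarithms.
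\end{enumerate}
\end{definition}

Thus $f\in\cC^{a,b}$ has size $z^aZ^{-b}=\eta^aZ^{a-b}=\eta^bz^{a-b}$ on $Z\geq1$, up to logarithms. We use the following standard properties of such expansions; see \cite{Mel,Gr}.
\begin{enumerate}
\item[(P1)] $\cC^{a,b}\cC^{a',b'}\subset\cC^{a+a',b+b'}$. The operator $\eta\partial_\eta$ preserves $\cC^{a,b}$, and $\partial_z$ maps it to $\cC^{a-1,b}$. We have $\eta\in\cC^{1,1}$ and $z\in\cC^{1,0}$, and smooth functions of $z$ lie in $\cC^{0,0}$. If $f\in\cC^{a,b}$ with $a,b>0$, then $e^f-1-f\in\cC^{2a,2b}$.
\item[(P2)] Modulo $\cC^{a+\ell,b}$, each $f\in\cC^{a,b}$ equals a finite sum $\eta^a\sum_j(\log\eta)^jf_j(Z)$ with $f_j\in\cG^{a-b}$. We call this sum the \emph{inner part} of $f$. Every such sum lies in $\cC^{a,b}$.
\item[(P3)] Modulo $\cC^{a,b+\ell}$, each $f\in\cC^{a,b}$ equals $\chi(Z-3)$ times a finite sum $\eta^b\sum_j(\log\eta)^jf_j(z)$ with $f_j\in\cF^{a-b}$. We call this sum the \emph{outer part} of $f$. Every such product lies in $\cC^{a,b}$.
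\item[(P4)] A series whose terms have orders $a,b\to\infty$ can be summed asymptotically, by multiplying the terms by cutoffs in $\eta$. A function lying in every $\cC^{a,a}$ is $O(\eta^\infty)$ with all its derivatives.
\end{enumerate}

Our first approximation is $(\varphi_0,G_0)$, where
\[
e^{G_0}=\eta A(Z)^{p-1}\frac{H_0(z)}{\mu z}.
\]
By Lemma \ref{layer}, $G_0-\log H_0$ is of class $\cC^{0,3}$ on $Z\geq1$.

\begin{proposition}[Formal solution]\label{formal}
There is a pair $(\varphi,G)$ for which $\cR_1$ and $\cR_2$ are $O(\eta^\infty)$ on $\mathcal M$ with all their derivatives, and
\[
G-G_0\in\cC^{\ell,1+\ell},\qquad \varphi-\varphi_0\in\cC^{1+\ell,1+\ell},\qquad \partial_z(\varphi-\varphi_0)-\eta k(Z)\in\cC^{1+\ell,1+\ell}.
\]
Here $k\in\cG^{-\ell}$ is a symbol of order $1$ at $-\infty$.
\end{proposition}

We call a pair $(\varphi,G)$ \emph{admissible} if $G-G_0\in\cC^{\ell,1+\ell}$ and both $\varphi-\varphi_0$ and its $z$-derivative lie in $\cC^{1,1+\ell}$.

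\begin{lemma}\label{vary}
Let $(\varphi,G)$ be admissible, $a\geq1$ and $b\geq1+\ell$. Let $\phi,\phi_z\in\cC^{a,b}$ and $g\in\cC^{a-1,b}$, with $g=0$ if $a=1$. Denote by $\dot\cR_j$ the change in $\cR_j$ when $(\phi,g)$ is added to $(\varphi,G)$. Then $\dot\cR_1\in\cC^{a,b}$ and $\dot\cR_2\in\cC^{a-1,b}$. Moreover:
\begin{enumerate}
\item[\rm(i)] if $\phi=0$, then $\dot\cR_1=\eta\big(A^{p-1}g-\frac\ell2c_0A^{-2}(A^2g_Z)_Z\big)$ modulo $\cC^{a+\ell,b}$;
\item[\rm(ii)] if $g=0$ and $\phi\in\cC^{a+1,b}$, then $\dot\cR_1\in\cC^{a+1,b}$, and $\dot\cR_2=-c_0\eta^{-1}A^{-2}(A^2\phi_z)_Z$ modulo $\cC^{a-1+\ell,b}$;
\item[\rm(iii)] the outer part of $\dot\cR$ is obtained by applying $\mathcal L$ to the outer part of $(\phi,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an admissible pair, $\xi-\xi_0\in\cC^{1,1+\ell}$, so $\xi$ and $\Lambda\xi$ lie in $\cC^{0,0}$. Also $\theta\in\cC^{-1,0}$ has inner part $(\beta\eta)^{-1}A'/A$, and $e^G\in\cC^{1,0}$ has inner part $\eta A^{p-1}$. Since $4\xi_0(0)^3=\beta$, the coefficient of $\partial_z$ in $\cT$ lies in $\cC^{1,0}$. Hence $\cT$ preserves every class $\cC^{a,b}$.

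The changes in $\xi$ and $\theta$ are $\dot\xi\in\cC^{a,b}$ and $\dot\theta\in\cC^{a-2,b}$. So a monomial of weight $n$ changes by an element of $\cC^{a-n,b}$ through $\dot\xi$, and by an element of $\cC^{a-1-n,b}$ through $\dot\theta$. Recall that $\eps^2=\eta^3$. By \eqref{P2}, all changes in $\eps^2\cP_2$ and $\eps^4\cP_0$ lie in $\cC^{a+1,b+3}$, except for the change of $6\eps^2\xi^2(\Lambda\theta+\theta^2)$ through $\dot\theta$, which lies in $\cC^{a,b+3}$. The term $\eps^2\cP_1$ changes by $\cC^{a,b+3}$ through $\dot\xi$ and by $\cC^{a-1,b+3}$ through $\dot\theta$.

The remaining terms of $\cR_1$ change by
\[
-\cT\phi-4\delta\xi^3\phi+e^G(e^g-1)\quad\text{modulo }\cC^{2a,2b}.
\]
Those of $\cR_2$ change by
\[
\tfrac\ell2\cT g-12\xi^2\theta\dot\xi-6\xi^2\Lambda\dot\xi\quad\text{modulo }\cC^{a,b}+\cC^{2a-2,2b},
\]
where the last class occurs only if $g\neq0$. This gives the first assertion.

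For (i) and (ii) we take inner parts. On them $\Lambda$ acts as $(\beta\eta)^{-1}\partial_Z$. In case (i) the terms quadratic in $g$ lie in $\cC^{2a-1,2b}$, and $a\geq1+\ell$. In case (ii) we have $\dot\xi=\phi_z/\beta$ modulo $\cC^{a+1,b}$. For (iii), note that the $\cP_j$, the quadratic terms, and the difference between $(\varphi,G)$ and $(\varphi_0,\log H_0)$ all increase the index $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formal}]
Say that an admissible pair has order $(a,b)$ if $\cR_1\in\cC^{a,b}$ and $\cR_2\in\cC^{a-1,b}$.

Consider first $(\varphi_0,G_0)$. The profile solves \eqref{euler}, and $\cT$ preserves the classes. Hence $\cR_1\in\cC^{1,3}$ and $\cR_2\in\cC^{0,3}$. The inner part of $\cR_1$ is $\eta(A^{p-1}-\mu Z-c_0A''/A)$, which is zero. The inner part of $\cR_2$ comes from $\cT G_0$, $\eps^2\cP_1$ and the terms depending on $z$ alone. It contains no $\log\eta$, and by Lemma \ref{layer} it is a symbol of order $\frac32$ at $-\infty$. In particular this pair has order $(1,1+\ell)$. We now alternate two steps.

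{\it From order $(a,a+\ell)$ to order $(a+\ell,a+\ell)$.} The coefficients of the inner part of $\cR_1$ lie in $\cG^{-\ell}$. By Lemma \ref{inner}(i) and Lemma \ref{vary}(i), we cancel this part with some $g\in\cC^{a-1,a+\ell}$. For $a=1$ there is nothing to cancel, and $g=0$. The new $\cR_2$ still lies in $\cC^{a-1,a+\ell}$, so the coefficients of its inner part lie in $\cG^{-1-\ell}$. By Lemma \ref{inner}(ii) and Lemma \ref{vary}(ii), we cancel it with
\[
\phi=\eta^{a+1}\sum_j(\log\eta)^j\int_0^Zk_j\in\cC^{a+1,a+\ell},\qquad k_j\in\cG^{-\ell}.
\]
This does not affect the inner part of $\cR_1$. For $a=1$ only $k_0=:k$ occurs, and it is a symbol of order $1$ at $-\infty$.

{\it From order $(a,a)$ to order $(a,a+\ell)$, for $a\geq1+\ell$.} The outer parts of $\cR_1$ and $\cR_2$ have coefficients in $\cF^0$ and $\cF^{-1}$. Lemma \ref{outer} gives functions $\phi_i,g_i$ that cancel them. We add
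\[
\phi=\eta^a\sum_i(\log\eta)^i\big(\phi_i(0)+\chi(Z-3)(\phi_i(z)-\phi_i(0))\big),\qquad
g=\eta^a\chi(Z-3)\sum_i(\log\eta)^ig_i(z).
\]
Then $\phi,\phi_z\in\cC^{a,a}$ and $g\in\cC^{a-1,a}$, and Lemma \ref{vary}(iii) applies.

Both steps preserve admissibility. We sum the corrections by (P4). By Lemma \ref{vary}, the sum has order $(a,a)$ for every $a$.
\end{proof}

\section{The energy estimate}

\subsection{The approximate solution}

Let $u^f$ be the function \eqref{form} given by Proposition \ref{formal}. We choose $r_0$ small, and then $t_0$ small depending on $r_0$. We work on $0<\tau\leq t_0$, and put $L=|\log\tau|$ and $\chi_L=\chi(Z/L)$. We distinguish three zones:
\begin{itemize}
\item the \emph{deep cavity} $z\leq-z_0$;
\item the \emph{main zone} $z\geq-z_0$, $r\leq r_0$;
\item the \emph{exterior} $r\geq r_0$.
\end{itemize}
In the main zone let $\Xi=r^{-1-\delta}$ and $\varrho=(z^2+\eta^2)^{1/2}$. We continue both into the other zones as constants in $r$.

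We first extend $\Phi^E$ to the deep cavity. Write $\Phi^E=\tau^{-\beta\delta}f(R)$, where $R=r/\tau^\beta$. Extend $f$ smoothly to $R\geq0$ so that it is nondecreasing, and constant near $0$. Then
\[
\tau^{1+\beta\delta}\big((\Phi^E_r)^4-\Phi^E_t\big)=f'^4-\beta Rf'-\beta\delta f\geq-3(\beta R/4)^{4/3}-\beta\delta f(R).
\]
The right side is strictly decreasing in $R$. It vanishes at $R=1$, since $4f'(1)^3=\beta$ and $h^E=0$ there. Hence
\begin{equation}\label{confine}
(\Phi^E_r)^4-\Phi^E_t\simeq\Xi^4\quad\text{in the deep cavity.}
\end{equation}

Next we define a smooth function $Q$ without zeros. For $Z\geq-L$ let $Q=\exp(\chi(-r/r_0)\log u^f)$. For $Z\leq-L$ continue it by
\[
\partial_r\log Q=\chi_L\,\partial_r\log u^f+(1-\chi_L)\,i\Phi^E_r .
\]
Thus $Q=1$ for $r\geq2r_0$, and $Q=e^{c(t)+i\Phi^E}$ for $Z\leq-2L$. The approximate solution is
\[
u^a=\chi(2Z/L)\,\chi(-r/r_0)\,Q .
\]
It is a real multiple of $Q$. For $-2L\leq Z\leq-L/2$ we have $A(Z)\lesssim e^{-cL^{3/2}}=O(\tau^\infty)$. So the cutoff in the cavity only produces errors of size $O(\tau^\infty)$.

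In this section we use the notation
\begin{gather*}
\rho=|Q|^2,\qquad h=|u^a|^{p-1},\qquad \sigma=\frac{Q_r}Q,\qquad M=\frac{\Delta Q}Q,\qquad n=-\re M,\\
V=2\im M_r-4n\im\sigma,\qquad \cV=\cV_1+i\cV_2=\frac{iQ_t+\Delta^2Q}Q+h .
\end{gather*}
The mass current of $Q$ is $2\im(\bar Q\partial_r\Delta Q-\bar Q_r\Delta Q)=\rho V$. Therefore
\begin{equation}\label{mass}
\rho_t+\dv(\rho V)=2\cV_2\rho .
\end{equation}

\begin{lemma}[Bounds on the coefficients]\label{coef}
\
\begin{enumerate}
\item[\rm(i)] We have $V=0$ for $r\leq c\tau^\beta$, and everywhere
\[
|\sigma|+\tau|D_t\sigma|+\tau|V_{rr}|\lesssim\Xi,\qquad |M|+\tau|D_tM|\lesssim\Xi^2,\qquad |V|/r+|V_r|\lesssim1/\tau .
\]
\item[\rm(ii)] In the main zone $n\simeq\Xi^2$. For $Z\leq-2L$, $n=|\sigma|^2$.
\item[\rm(iii)] For $Z\geq-L$, $\cV$ and its derivatives are $O(\Xi^{-N})$ for every $N$. For $Z\leq-L$, as $\tau\to0$,
\begin{gather*}
\cV_1\geq\big(c(1-\chi_L^2)-o(1)\big)\Xi^4\varrho,\qquad |\cV_1|+\tau|D_t\cV_1|\lesssim\Xi^4\varrho,\\
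\Xi|\partial_r\cV_2|+|\Delta\cV_2|\lesssim\Xi^2\varrho^{1/2}/\tau .
\end{gather*}
\item[\rm(iv)] We have $h\lesssim\Xi^4$ and $\tau|D_th|\lesssim h+1+\Xi^4\varrho\,1_{Z\leq0}$. For $|Z|\leq1$, $h\simeq\Xi^4\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the exterior all these functions are smooth and bounded up to $t=0$.

In the main zone, let $\cS^m$ be the class of functions with $|(\varrho\partial_z)^i(\eta\partial_\eta)^jf|\lesssim\varrho^m$ for all $i,j$. Then $\chi_L\in\cS^0$. The operator $\eps\Lambda=\Xi^{-1}\partial_r$ maps $\cS^m$ to $\cS^{m+1/2}$, since $\eps\leq\varrho^{3/2}$. We write $O_*(\eta^a)$ for a function each of whose derivatives of this kind is bounded by $\eta^a$ times a power of $|\log\eta|$.

Write $Q$ in the form \eqref{form}, so that $\sigma=\Xi(i\xi+\eps\theta)$. By Proposition \ref{formal},
\begin{equation}\label{xitheta}
\xi-\xi_0=\chi_L\Big(\frac{1-z}\beta\eta k(Z)+O_*(\eta^{1+\ell})\Big),\qquad
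\eps\theta=\chi_L\Big(\frac{\eta^{1/2}}\beta\frac{A'}A+O_*(\eta^{\frac12+\ell})\Big).
\end{equation}
By the symbol bounds on $k$ and $A'/A$, we get $\xi-\xi_0\in\cS^1$ and $\eps\theta\in\cS^{1/2}$. Both functions and their $\eps\Lambda$-derivatives tend to zero as $r\to0$. Since $M=\sigma^2+\sigma_r+\frac{d-1}r\sigma$, it follows that
\[
\Xi^{-2}n-\xi_0^2\in\cS^1,\qquad \Xi^{-2}\im M\in\cS^{1/2},\qquad \Xi^{-3}V+4\xi_0^3\in\cS^1,
\]
and that $n\simeq\Xi^2$ for small $r_0$. By \eqref{fields} and $4\xi_0(0)^3=\beta$,
\[
r^{1/\beta}D_t\in\cS^1\partial_z+\cS^0\eta\partial_\eta,\qquad r^{1/\beta}V_r\in\cS^0,\qquad r^{1/\beta}V_{rr}\in\Xi\,\cS^{1/2}.
\]
As $r^{-1/\beta}\lesssim1/\tau$, this proves (i) and (ii) in the main zone.

Where $u^a=u^f$, the derivatives $\varrho\partial_z\log h$ and $\eta\partial_\eta\log h$ are $O(1)$ for $Z\geq0$ and $O(\langle Z\rangle^{3/2})$ for $Z\leq0$. In the latter region $h\lesssim\Xi^4\eta A^{p-1}$. This gives (iv). The first part of (iii) follows from Proposition \ref{formal}.

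Let now $Z\leq-L$, still in the main zone. By \eqref{mass},
\[
\partial_r\cV_2=D_t\re\sigma+V_r\re\sigma+\tfrac12\partial_r\dv V\in r^{-1/\beta}\,\Xi\,\cS^{1/2}.
\]
This gives the bounds on $\cV_2$. Integrating \eqref{xitheta} in $r$ from $Z=0$ shows that the phase of $Q$ is $\Phi^E+\eps^{-1}O_*(\eta^{1+\ell})$. Its contribution to \eqref{res} enters to first order through $\cT$ and $\delta\xi^3$. Hence
\[
\Xi^{-4}\cV_1=-H_0-\eps^2\cP_2+\eps^4\cP_0+O_*(\eta^{1+\ell})\in\cS^1 .
\]
For $-2L\leq Z\leq-L$, by \eqref{xitheta} and Lemma \ref{layer}, the right side equals $(1-\chi_L^2)\mu|z|+o(\varrho)$. For $Z\leq-2L$ we have $\theta=0$ and $\xi=\xi_0$, and it equals $-H_0+o(\varrho)$.

In the deep cavity $\sigma=i\Phi^E_r$, $n=(\Phi^E_r)^2$ and $V=-4(\Phi^E_r)^3+2\partial_r\Delta\Phi^E$. These are smooth on the scale $\tau^\beta$ and vanish near $r=0$. Also $\cV_1=(\Phi^E_r)^4-\Phi^E_t+o(\Xi^4)$ and $\partial_r\cV_2=\frac12\partial_r\dv V$. The bounds follow by scaling and \eqref{confine}.
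\end{proof}

\subsection{The linearized flow}

Let $B=\Delta+2\sigma\partial_r$, so that $\Delta(Q\psi)=Q(M\psi+B\psi)$.

\begin{lemma}\label{identity}
For radial $\psi$,
\[
Q^{-1}\Delta^2(Q\psi)=\frac{\Delta^2Q}Q\psi+iV\psi_r+\mathcal K\psi ,
\]
where $\mathcal K$ is the symmetric operator on $L^2(\rho\,dx)$ with quadratic form $\int\rho(|B\psi|^2+2n|\psi_r|^2)dx$.
\end{lemma}

\begin{proof}
Let $\phi$ be a radial test function, and let $\bar B=\Delta+2\bar\sigma\partial_r$. Then
\begin{align*}
\int\big(\Delta^2(Q\psi)-\psi\Delta^2Q\big)\overline{Q\phi}
&=\int\Delta(Q\psi)\overline{\Delta(Q\phi)}-\Delta Q\,\overline{\Delta(Q\phi\bar\psi)}\\
&=\int\rho\big(B\psi\overline{B\phi}-2M\psi_r\bar\phi_r+\bar\phi(\bar MB\psi-M\bar B\psi)\big).
\end{align*}
Integrating by parts, the contribution of $\im M$ to the middle term is
\[
\int\rho\bar\phi\cdot2i\big(\im M\,\Delta\psi+(\im M_r+2\re\sigma\im M)\psi_r\big).
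\]
Also $\bar MB\psi-M\bar B\psi=-2i\im M\,\Delta\psi+4i\im(\bar M\sigma)\psi_r$. These two contributions add up to $\int\rho\bar\phi\,iV\psi_r$.
\end{proof}

For $v=Q\psi$ and $\psi_1=\re\psi$, define
\begin{align*}
\mathfrak e(\psi)&=|B\psi|^2+2n|\psi_r|^2+\cV_1|\psi|^2+(p-1)h\psi_1^2,\qquad \cE(v)=\int\rho\big(\mathfrak e(\psi)+C_*|\psi|^2\big)dx,\\
\cN(v)&=\int\rho\Big(|\Delta\psi|^2+\Xi^2|\psi_r|^2+(1+\Xi^4\varrho\,1_{Z\leq-L})|\psi|^2+(h+\Xi^4\varrho\,1_{Z\leq0})\psi_1^2\Big)dx .
\end{align*}
Here $C_*$ is a large constant. By Lemma \ref{coef}, the integrand of $\cN(v)$ is comparable to $|v|^2+|v_r|^2+|\Delta v|^2$ up to a factor $\Xi^{\pm4}$. In particular
\begin{equation}\label{equiv}
\|v\|_2^2\leq\cN(v)\lesssim\tau^{-C}\|v\|_{H^2}^2 .
\end{equation}

\begin{lemma}[Coercivity]\label{coercive}
If $C_*$ is large and $t_0$ is small, then $\cE(v)\simeq\cN(v)$.
\end{lemma}

\begin{proof}
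The upper bound follows from Lemma \ref{coef}. For the lower bound, let
\[
\cN_0=\int\rho\Big(|\Delta\psi|^2+\Xi^2|\psi_r|^2+(1+(1-\chi_L^2)\Xi^4\varrho)|\psi|^2+h\psi_1^2\Big)dx .
\]
For $r\leq r_0$ we have $|\sigma|^2\lesssim n$, and so $|B\psi|^2+2n|\psi_r|^2\gtrsim|\Delta\psi|^2+n|\psi_r|^2$. In the deep cavity $\rho$ is constant in $r$ and $\cV_1\gtrsim\Xi^4$. There we recover $\Xi^2|\psi_r|^2$ by interpolation between $\Delta\psi$ and $\Xi^2\psi$, with a cutoff supported in $z\leq-z_0/2$. In the exterior we interpolate in the same way and take $C_*$ large. By Lemma \ref{coef}(iii), this gives $\cN_0\lesssim\cE+o(1)\cN$.

It remains to show that $\cN\lesssim\cN_0$. Only the region $-2L\leq Z\leq0$ matters. Fix $t$ and use $Z$ as the coordinate there. Put
\[
\vartheta=\chi_L\frac{A'}A,\qquad \rho_*=\exp\Big(2\int_0^Z\vartheta\Big).
\]
By \eqref{xitheta}, $\rho\,dx$ is comparable to $\rho_*\,dZ$ times a function of $t$. Also $\Xi^2|\psi_r|^2\simeq\Xi^4\eta|\psi_Z|^2$ and $\varrho=\eta\langle Z\rangle$.

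Let $g(0)=0$. Expanding $\int_{-2L}^0\rho_*|g'+\vartheta g|^2\geq0$ gives
\[
\int_{-2L}^0\rho_*(\vartheta^2+\vartheta')|g|^2\leq\int_{-2L}^0\rho_*|g'|^2 .
\]
Now $\vartheta^2+\vartheta'=\chi_L^2A''/A+O(L^{-1/2})1_{Z\leq-L}$, and $A''/A\simeq\langle Z\rangle$ by \eqref{Aeq}. Hence
\begin{equation}\label{hardy}
\int_{-2L}^0\rho_*\langle Z\rangle|g|^2\lesssim\int_{-2L}^0\rho_*\big(|g'|^2+(1-\chi_L^2)\langle Z\rangle|g|^2\big).
\end{equation}

We apply \eqref{hardy} to $g=\psi-\psi^0$, where $\psi^0$ is the value of $\psi$ at $Z=0$. We have $|\psi^0|^2\lesssim\int_{-1}^0(|\psi_Z|^2+|\psi|^2)dZ$, and $\rho_*=O(\tau^\infty)$ for $Z\leq-L$. So the terms in $\psi^0$ on $Z\leq-L$ contribute $O(\tau^\infty)\cN_0$. Thus $\int_{Z\leq-L}\rho\,\Xi^4\varrho|\psi|^2\lesssim\cN_0$.

For $\psi_1$ on the whole region, we use in addition $\int\rho_*\langle Z\rangle\,dZ\lesssim1$ and $(\re\psi^0)^2\lesssim\int_{-1}^0(|\psi_Z|^2+\psi_1^2)dZ$. The last integral is controlled by $\cN_0$, because $h\simeq\Xi^4\eta$ for $|Z|\leq1$.
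\end{proof}

\begin{proposition}[Energy estimate]\label{energy}
Let $v$ be radial and smooth with values in every $H^k$, and let
\[
iv_t+\Delta^2v+F'(u^a)v=f,
\]
where $F'$ is the real-linear differential of $F$. Then
\[
\Big|\frac d{dt}\cE(v)\Big|\lesssim\frac1\tau\cN(v)+\cN(v)^{1/2}\cN(f)^{1/2}.
\]
\end{proposition}

\begin{proof}
Since $u^a/Q$ is real, $F'(u^a)v=Q(h\psi+(p-1)h\psi_1)$. By Lemma \ref{identity},
\[
D_t\psi=i\mathcal H\psi-\cV_2\psi-if/Q,\qquad \mathcal H\psi=\mathcal K\psi+\cV_1\psi+(p-1)h\psi_1 .
\]
The operator $\mathcal H$ is symmetric on the real Hilbert space $L^2(\rho\,dx)$, with quadratic form $\int\rho\,\mathfrak e$. By \eqref{mass},
\[
\frac d{dt}\int\rho\,\mathfrak e=\int\rho\,(D_t\mathfrak e+2\cV_2\mathfrak e).
\]
We insert the equation for $D_t\psi$. The term $i\mathcal H\psi$ contributes $2\re\langle\mathcal H\psi,i\mathcal H\psi\rangle=0$. The term $-if/Q$ contributes $O(\cN(v)^{1/2}\cN(f)^{1/2})$. The term $-\cV_2\psi$ cancels $2\cV_2\mathfrak e$, up to derivatives of $\cV_2$. What remains is the integral of $\rho$ times
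\begin{align*}
&2\re\big(\overline{B\psi}\,[D_t,B]\psi\big)+2(D_tn-2nV_r)|\psi_r|^2+(D_t\cV_1)|\psi|^2+(p-1)(D_th)\psi_1^2\\
&\qquad-2\re\big(\overline{B\psi}\,(2\psi_r\partial_r\cV_2+\psi B\cV_2)\big)-4n\,\partial_r\cV_2\re(\bar\psi_r\psi).
\end{align*}
With $\tilde\sigma=2\sigma+\frac{d-1}r$, the commutator is
\[
[D_t,B]\psi=-2V_r\psi_{rr}+(D_t\tilde\sigma-\tilde\sigma V_r-V_{rr})\psi_r .
\]
On the support of $V$ we have $1/r\lesssim\Xi$. So Lemma \ref{coef}(i) gives
\[
|B\psi|+\tau|[D_t,B]\psi|\lesssim|\Delta\psi|+\Xi|\psi_r| .
\]
By Lemma \ref{coef}(i), (iii) and (iv), each of the remaining terms is now bounded by $C/\tau$ times the integrand of $\cN(v)$.

Finally, $\sup h\lesssim\tau^{-\frac43(1-\beta)}\leq\tau^{-2}$. Hence
\[
\Big|\frac d{dt}\|v\|_2^2\Big|\lesssim\int\rho h|\psi_1||\psi|\,dx+\|f\|_2\|v\|_2\lesssim\frac1\tau\cN(v)+\cN(v)^{1/2}\cN(f)^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

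We take $p_0=1+2/\ell_0$, with $\ell_0$ from Proposition \ref{cavity}.

{\bf Step 1: an error which is flat at $t=0$.} The function $u^a$ is smooth on $[-t_0,0]\times\R^d$ away from $(0,0)$, and it is supported in $c\tau^\beta\leq r\leq2r_0$. Each of its derivatives is bounded by a negative power of $\tau+r$. By Proposition \ref{formal}, the error $e^a=iu^a_t+\Delta^2u^a+F(u^a)$ is smooth on the whole slab and vanishes to infinite order at $(0,0)$.

We determine a series $u^\sharp=\sum_{j\geq1}t^ju_j(x)$ recursively, by requiring that
\[
e=e^a+iu^\sharp_t+\Delta^2u^\sharp+F(u^a+u^\sharp)-F(u^a)
\]
have zero Taylor series at $t=0$ for $x\neq0$. By induction each $u_j$ is smooth, radial, supported in $r\leq2r_0$, and vanishes to infinite order at $x=0$. Borel's theorem gives a smooth radial function $u^\sharp$ with this Taylor series and this support. It vanishes to infinite order at $(0,0)$. The error $e$ of $\tilde u=u^a+u^\sharp$ then satisfies $\|e(t)\|_{H^k}=O(\tau^\infty)$ for every $k$.

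The coefficients of $F'(\tilde u)-F'(u^a)$ and their derivatives are $O(\Xi^{-N})$ for every $N$. By the remark before \eqref{equiv}, this operator is uniformly bounded in the norm $\cN^{1/2}$. So Proposition \ref{energy} also holds with $\mathcal B=F'(\tilde u)$ in place of $F'(u^a)$.

{\bf Step 2: linear estimates.} Let $iv_t+\Delta^2v+\mathcal Bv=f$, with $v$ radial and $v(t_*)=0$ at some $t_*<0$. By Lemma \ref{coercive}, Proposition \ref{energy}, \eqref{equiv} and Gronwall's inequality, there is a constant $C_0$ independent of $t_*$ such that
\begin{equation}\label{low}
\|v(t)\|_2\lesssim\int_t^{t_*}|s|^{-C_0}\|f(s)\|_{H^2}\,ds,\qquad -t_0\leq t\leq t_* .
\end{equation}

For the higher norms let $k=2m+2$ and $v_m=\Delta^mv$. Then
\[
i\partial_tv_m+(\Delta^2+\mathcal B)v_m=\Delta^mf-[\Delta^m,\mathcal B]v .
\]
The operator $\mathcal B$ is symmetric, and all derivatives of its coefficients are bounded by powers of $1/\tau$. Therefore
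\begin{align*}
\Big|\frac d{dt}\re\langle(\Delta^2+\mathcal B)v_m,v_m\rangle\Big|
&\lesssim\tau^{-C}\|v\|_{H^k}\big(\|v\|_{H^{k-1}}+\|f\|_{H^k}\big)\\
&\lesssim\|v\|_{H^k}^2+\tau^{-C'}\big(\|v\|_2^2+\|f\|_{H^k}^2\big),
\end{align*}
by interpolation. Interpolation also gives $\|v\|_{H^k}^2\lesssim\re\langle(\Delta^2+\mathcal B)v_m,v_m\rangle+\tau^{-C'}\|v\|_2^2$. Using \eqref{low} and Gronwall's inequality, we find constants $C_k$ such that
\begin{equation}\label{high}
\|v(t)\|_{H^k}\lesssim_k\sup_{t\leq s\leq t_*}|s|^{-C_k}\|f(s)\|_{H^k}.
\end{equation}

{\bf Step 3: solving backward in time.} Take $t_j\nearrow0$. Let $\tilde u+v_j$ be the solution of the equation in \eqref{eq} with $v_j(t_j)=0$, on its maximal interval to the left of $t_j$. Then $v_j$ solves the linear equation of Step 2 with
\[
f=-e-\big(F(\tilde u+v_j)-F(\tilde u)-\mathcal Bv_j\big).
\]
Since $F$ is a polynomial, for $\|v_j\|_\infty\leq1$ we have
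\begin{equation}\label{tame}
\|f\|_{H^k}\lesssim_k\|e\|_{H^k}+\tau^{-C_k'}\|v_j\|_\infty\|v_j\|_{H^k}.
\end{equation}

Fix an even $k>d/2$, and let $N=C_k+C_k'+1$. Suppose that $\|v_j\|_{H^k}\leq\tau^N$ on $[t,t_j]$. Then \eqref{high} and \eqref{tame} give $\|v_j\|_{H^k}\lesssim\tau^{N+1}$ there. By continuity, there is $T>0$ independent of $j$ such that $v_j$ exists on $[-T,t_j]$ and $\|v_j\|_{H^k}\leq\tau^N$.

Each repetition of this estimate gains at least one power of $\tau$. So $\|v_j\|_{H^k}=O(\tau^\infty)$ uniformly in $j$. In particular $\|v_j\|_\infty=O(\tau^\infty)$. For any larger even $k$, the second term in \eqref{tame} can then be absorbed in \eqref{high} for small $\tau$. On the rest of $[-T,t_j]$ the usual persistence of regularity applies. Hence $\|v_j\|_{H^k}=O(\tau^\infty)$ for every $k$, uniformly in $j$.

By the Arzel\`a--Ascoli theorem, a subsequence of $v_j$ converges locally smoothly to a function $v$ with the same bounds. Thus $u=\tilde u+v$ is a smooth radial solution on $[-T,0)$. By the equation, all time derivatives of $v$ are also $O(\tau^\infty)$ in every $H^k$.

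The solution is Schwartz. Indeed, for $r\geq2r_0$ we have $u=v$. For a smooth weight $a$ supported there,
\[
(i\partial_t+\Delta^2)(av)=[\Delta^2,a]v-|v|^{p-1}av .
\]
Take for $a$ bounded approximations of $\langle x\rangle^l$ at infinity. The commutator is controlled in $H^k$ by $\|\langle x\rangle^{l-1}v\|_{H^{k+3}}$. Integrating from $t=0$ and using induction on $l$, we get $\langle x\rangle^lv\in H^k$ for all $k$ and $l$.

{\bf Step 4: the singularity.} The difference $u-u^a=u^\sharp+v$ is bounded, and smooth up to $t=0$. We have
\[
|u^a|^{p-1}\lesssim\Xi^4\lesssim\tau^{-\frac43(1-\beta)} .
\]
On the shell $\frac14\leq z\leq\frac12$, whose volume is comparable to $\tau^{\beta d}$, the reverse inequalities hold as well. This gives
\[
\|u(t)\|_\infty^{p-1}\simeq\tau^{-\frac43(1-\beta)},\qquad \int_{\R^d}|u(t)|^{\frac{d(p-1)}4}dx\gtrsim\tau^{-\frac d3(1-4\beta)} .
\]
For $r\leq\frac12\tau^\beta$ we have $u^a=0$ and $u^\sharp+v=O(\tau^\infty)$. Translating time by $T$ completes the proof of Theorem \ref{main}. \qed

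\end{document}
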